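\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ee}{\mathsf{e}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Sharp quantitative Struwe decomposition]{Critical anisotropic $p$-Laplace equations with bubbling: the sharp quantitative Struwe decomposition}
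\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N\ge2$, $1<p<N$, and let $\Delta_p^H$ be the $p$-Laplacian of a uniformly elliptic Minkowski norm $H$ of class $C^3$, not necessarily even. We prove that for every nonnegative $u\in D^{1,p}(\R^N)$ there are finitely many Sobolev bubbles $U_i$ such that
\[
\Big\|\nabla\Big(u-\sum_iU_i\Big)\Big\|_{L^p}^p\le C\exp\big(C\|\nabla u\|_{L^p}^p\big)\,\big\|\Delta_p^Hu+u^{p^*-1}\big\|_{D^{-1,p'}},
\]
where $C$ depends only on $N$, $p$ and $H$. For two or more bubbles the exponent $p$ on the left is optimal in every dimension, unless the operator is linear. This is the quasilinear counterpart of the theorems of Figalli--Glaudo and Deng--Sun--Wei for the Laplacian. The stability estimates of Ciraolo--Gatti, Liu--Zhang and Antonini--Ciraolo--Gatti for nonlinear operators were confined to one bubble.

The proof removes the bubbles one at a time, starting from the most concentrated. It rests on a deficit which is stable under cutting, a first-contact argument for almost solutions, and a weighted $L^p$ estimate for the linearized operator. The recent classification of solutions without finite energy makes the cost of each removal independent of the number of bubbles.
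\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}

Fix $N\ge2$ and $1<p<N$. Let $H:\R^N\to[0,\infty)$ be convex, positively homogeneous of degree one, and positive away from the origin. It need not be even. We assume the following throughout.

\smallskip
\noindent\textbf{Hypothesis (H).} $H\in C^3(\R^N\setminus\{0\})$, and $D^2(H^2)(\xi)$ is positive definite for all $\xi\ne0$.
\smallskip

With $A=\nabla(H^p/p)$, the critical equation is
\begin{equation}\label{eq_main}
-\Delta_p^Hu:=-\dv A(\nabla u)=u^{q}\quad\text{in }\R^N,\qquad u\ge0,\qquad q=p^*-1,\quad p^*=\frac{Np}{N-p}.
\end{equation}
The usual $p$-Laplacian is the case $H(\xi)=|\xi|$. Put
\[
p'=\frac p{p-1},\qquad a=\frac{N-p}{p},\qquad\alpha=\frac{N-p}{p-1},\qquad K=\alpha^{-1}N^{-1/(p-1)},\qquad r(x)=\sup_{H(\xi)\le1}(-\xi\cdot x).
\]
The \emph{bubbles} are the solutions
\[
U=(1+Kr^{p'})^{-a},\qquad U_{x_0,\lambda}(x)=\lambda^{-a}U\Big(\frac{x-x_0}{\lambda}\Big)\qquad(x_0\in\R^N,\ \lambda>0).
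\]
There are no other nonzero solutions. For the Laplacian this is the theorem of Caffarelli, Gidas and Spruck \cite{CGS89}. In the space $D^{1,p}=\{u\in L^{p^*}(\R^N):\nabla u\in L^p(\R^N)\}$ it was proved in \cite{DMMS14,Vet16,Sci16} for the Euclidean norm, and by Ciraolo, Figalli and Roncoroni \cite{CFR20} for general $H$. The energy assumption has now been removed by Zhang \cite{Zha26} in the Euclidean case and by Le \cite{Le26} in the anisotropic case.

In variational problems and in gradient flows one meets almost solutions, and one needs a quantitative form of this classification. For $0\le u\in D^{1,p}$ define the energy, the residual and the \emph{deficit} by
\[
E(u)=\int H(\nabla u)^p,\qquad\cR(u)[\varphi]=\int\big(A(\nabla u)\cdot\nabla\varphi-u^q\varphi\big),\qquad\delta(u)=\sup_{\|\nabla\varphi\|_p\le1}\cR(u)[\varphi],
\]
where $\varphi\in D^{1,p}$. All bubbles have the same energy $m=E(U)=\int U^{p^*}$. A sequence with bounded energy and vanishing deficit approaches the set of finite sums of bubbles. This is Struwe's decomposition \cite{Str84}; see Mercuri and Willem \cite{MW10} for the $p$-Laplacian, and Antonini, Ciraolo and Gatti \cite{ACG26} for anisotropic operators. The problem is to find the rate.

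For the Laplacian the answer is known. Ciraolo, Figalli and Maggi \cite{CFM18} bounded the distance by $C\delta$ in the case of one bubble. Figalli and Glaudo \cite{FG20} proved the same bound for several bubbles when $3\le N\le5$, and showed that it fails when $N\ge6$. Deng, Sun and Wei \cite{DSW25} found the optimal rates in the remaining dimensions: $\delta|\log\delta|^{1/2}$ for $N=6$, and $\delta^{(N+2)/(2(N-2))}$ for $N\ge7$.

For the Euclidean $p$-Laplacian, Figalli and Zhang \cite{FZ22} obtained the sharp stability of the Sobolev inequality. For the equation, Ciraolo and Gatti \cite{CG25} proved a stability estimate near one bubble, and Liu and Zhang \cite{LZ25} obtained the optimal one-bubble exponent. A one-bubble estimate for perturbations of the anisotropic equation is in \cite{ACG26}. To our knowledge no rate was known for two or more bubbles when the operator is nonlinear, even for the Euclidean norm. We determine the optimal rate for all $N$, $p$ and $H$.

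\subsection{Why the semilinear arguments do not carry over}

\emph{Superposition is nonlinear.} The proofs in \cite{FG20,DSW25} linearize around a sum of bubbles. Consider two bubbles of unit scale at distance $R$. Between them both look like fundamental solutions, and a sum of fundamental solutions is in general not $\Delta_p^H$-harmonic. In that region the correction is as large as the bubbles themselves, so it cannot be treated as a perturbation. Its energy is of order $R^{-\alpha}$, which is also the order of the smallest deficit of such a configuration. This is the origin of our exponent.

\emph{Cutting destroys the deficit.} If a bubble is cut off at radius $R$, the energy changes by $R^{-\alpha}$, but the deficit becomes as large as $R^{-\alpha/p'}$. We therefore measure the residual in another way (Definition \ref{def_almost}). The new quantity is controlled by $\delta$, and cutting changes it only by $R^{-\alpha}$. This allows an induction on the number of bubbles, with no analysis of bubble trees.

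\emph{The error is rough.} A function with small deficit satisfies no pointwise bound and no Pohozaev identity. We run a first-contact argument with integral norms, and we replace the Pohozaev identity by a test with the dilation mode of the bubble.

\emph{The range $p<2$.} Here energy estimates give only the rate $\delta^{1/2}$. To reach $\delta^{1/p}$ we need a global Calder\'on--Zygmund estimate for the linearized operator, whose coefficients are unbounded at the center of the bubble and at infinity (Lemma \ref{lem_dual}).

\emph{Relation to earlier work.} The first-contact scheme of Section \ref{sec_contact} is modeled on the one used for exact solutions by Zhang \cite{Zha26} and Le \cite{Le26}; see also Qin and Zhang \cite{QZ26}. From \cite{Le26} we use the classification, the expansion at a pole and a Morrey-type bound. They are stated in Section \ref{subsec_quoted}. Testing with the dilation mode to bound interactions goes back to Bahri \cite{Bah89} and is central in \cite{FG20,DSW25}. For the Euclidean norm, the nondegeneracy of the bubble is proved in \cite{FN19,PV21,FZ22}, and coercivity estimates like Proposition \ref{prop_coercive} are proved in \cite{FZ22,LZ25}. Our proof of that proposition follows their compactness strategy. The relative energy of Section \ref{subsec_hardy} is the usual shifted energy of the $p$-Laplacian \cite{DE08}. Lemma \ref{lem_hardy} is a variant of the Picone argument \cite{AH98}, and Lemma \ref{lem_dual} uses Agmon's method of weights \cite{Agm82}.

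\subsection{Main results}

For bubbles $U_i=U_{x_i,\lambda_i}$ and $U_j=U_{x_j,\lambda_j}$ with $\lambda_i\le\lambda_j$, define their interaction by
\[
Q(U_i,U_j)=Q(U_j,U_i)=\bigg(\frac{\lambda_i\,\lambda_j^{p'-1}}{(\lambda_j+|x_i-x_j|)^{p'}}\bigg)^{a}.
\]
It is comparable to $\lambda_i^aU_j(x_i)$. Empty sums and empty maxima are zero.

\begin{theorem}\label{thm_main}
Let $N\ge2$, $1<p<N$, and assume \textup{(H)}. There is a constant $C=C(N,p,H)$ with the following property. For every nonnegative $u\in D^{1,p}$ there are an integer $\nu\ge0$ and bubbles $U_1,\dots,U_\nu$ such that
\[
\Big\|\nabla\Big(u-\sum_{i=1}^\nu U_i\Big)\Big\|_p^p+|E(u)-\nu m|+\max_{i\ne j}Q(U_i,U_j)\le Ce^{CE(u)}\,\delta(u).
\]
\end{theorem}

In particular, if $\nu\ge1$ and $|E(u)-\nu m|\le m/2$, then the distance from $u$ to the sums of $\nu$ bubbles is at most $C^\nu\delta(u)^{1/p}$. The constant $C$ comes from a compactness argument, but it does not depend on $\nu$. We do not claim that the exponential growth in $\nu$ is optimal. The power of $\delta$ is optimal whenever the operator is nonlinear.

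\begin{theorem}\label{thm_sharp}
Assume \textup{(H)}, and exclude the case in which $p=2$ and $H^2$ is a quadratic form. For every $\nu\ge2$ there are $c>0$ and nonnegative $u_n\in D^{1,p}$ with $E(u_n)\to\nu m$ and $0<\delta(u_n)\to0$, such that
\[
\|\nabla(u_n-\sigma)\|_p^p\ge c\,\delta(u_n)
\]
for every finite sum $\sigma$ of bubbles.
\end{theorem}

Thus the dependence of the rate on the dimension, found in \cite{FG20,DSW25}, is special to linear operators. For $p=2$, every norm satisfying (H) whose square is not quadratic has the optimal rate $\delta^{1/2}$, however close it is to the Euclidean norm. For a single bubble the rate is better, and the proof gives the anisotropic version of the theorem of Liu and Zhang \cite{LZ25}.

\begin{theorem}\label{thm_one}
Assume \textup{(H)}. If $0\le u\in D^{1,p}$ and $|E(u)-m|\le m/2$, there is a bubble $V$ with $\|\nabla(u-V)\|_p^{\max\{1,p-1\}}\le C(N,p,H)\,\delta(u)$.
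\end{theorem}

\subsection{Organization}

Section \ref{sec_prelim} states the quoted results, introduces almost solutions and proves a Hardy inequality. Sections \ref{sec_linear} and \ref{sec_one} treat functions close to one bubble. Section \ref{sec_contact} contains the first-contact argument. Theorems \ref{thm_main} and \ref{thm_one} are proved in Section \ref{sec_removal}, and Theorem \ref{thm_sharp} in Section \ref{sec_sharp}.

\section{Preliminaries}\label{sec_prelim}

Unless we say otherwise, $c,C>0$ depend only on $N,p,H$. Such constants are called \emph{structural}, and $\simeq$ denotes comparability up to them. Integrals without a domain are over $\R^N$. We write $B_t(x)$ for Euclidean balls, $B_t=B_t(0)$, and $\cW_t=\{r<t\}$ for Wulff balls. A function of $r$ is called \emph{radial}, and we identify it with its profile. We put $p_*=(p^*)'$ and note that
\[
\alpha=ap',\qquad N/p^*=a,\qquad(\alpha+1)(p-1)=N-1,\qquad\alpha q=N+p',\qquad\frac1{p_*}=\frac1{p'}+\frac1N.
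\]
We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set $\chi_t=\chi(\cdot/t)$.

\subsection{The operator and the bubble}

The following facts are elementary; see \cite[Lemmas 2.1 and 2.10]{Le26}. The map $A$ is a bijection of $\R^N$, positively homogeneous of degree $p-1$, and $A(\xi)\cdot\xi=H(\xi)^p$. For $\xi\ne0$ the eigenvalues of the symmetric matrix $DA(\xi)$ are comparable to $|\xi|^{p-2}$, and $DA(\xi)\xi=(p-1)A(\xi)$. One has $H(-\nabla r)=1$ and $\nabla H(-\nabla r)=-x/r$, so $A(\nabla f(r))=-|f'|^{p-1}x/r$ for nonincreasing $f$. By (H) and Legendre duality, $r\in C^3(\R^N\setminus\{0\})$. The function
\[
\Phi=K^{-a}r^{-\alpha}
\]
is $\Delta_p^H$-harmonic away from $0$. It satisfies $U\le\Phi$, $U/\Phi\to1$ at infinity, and
\begin{equation}\label{eq_flux}
\int A(\nabla\Phi)\cdot\nabla\chi_t=M:=\int U^q\qquad(t>0).
\end{equation}

Let $\ee(\xi,\eta)=(|\xi|+|\eta|)^{p-2}|\eta|^2$, with $\ee(0,0)=0$. Integrating $DA$ along segments gives
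\begin{equation}\label{eq_mono}
\big(A(\xi+\eta)-A(\xi)\big)\cdot\eta\simeq\ee(\xi,\eta),\qquad\big|H(\xi+\eta)^p-H(\xi)^p-pA(\xi)\cdot\eta\big|\le C\ee(\xi,\eta).
\end{equation}
For $\xi\ne0$ put $\cN(\xi,\eta)=A(\xi+\eta)-A(\xi)-DA(\xi)\eta$ and $t=|\eta|/|\xi|$. Since $A$ is $C^2$ away from $0$, the ratio $|\cN|/|\xi|^{p-1}$ is at most $Ct^2$ for $t\le1$. It is at most $Ct^{\max\{1,p-1\}}$ for $t\ge1$. Hence
\begin{equation}\label{eq_N}
|\xi|\,|\cN(\xi,\eta)|\le C\ee(\xi,\eta),\qquad\text{and}\qquad\big(|\xi|^{2-p}|\cN(\xi,\eta)|\big)^p\le C\ee(\xi,\eta)\quad\text{if }p<2.
\end{equation}
For $f\in L^{p_*}$ let $\cG f\in D^{1,p}$ be the solution of $-\Delta_p^Hv=f$. By \eqref{eq_mono} the weak comparison principle holds, and $\cG:L^{p_*}\to D^{1,p}$ is continuous and order preserving.

\subsection{Quoted results}\label{subsec_quoted}

\begin{theorem}[{\cite[Theorems 1.1 and 1.4]{Le26}}]\label{thm_Le}
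\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every nonzero weak solution $u\in W^{1,p}_{\rm loc}(\R^N)$ of \eqref{eq_main} is a bubble.
\item Let $W$ be a positive $C^1$ solution of $\Delta_p^HW=0$ in a punctured neighborhood of $0$. Suppose that $W/\Phi$ is bounded and that $\int A(\nabla W)\cdot\nabla\chi_t=M$ for small $t$. Then there is $\beta\in\R$ such that the functions $z_s(x)=(W-\Phi)(sx)-\beta$ satisfy, as $s\to0$,
\[
z_s\to0\ \text{ in }L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}(\R^N\setminus\{0\}),\qquad s^\alpha\nabla z_s\to0\ \text{ in }L^\infty_{\rm loc}(\R^N\setminus\{0\}).
\]
\end{enumerate}
\end{theorem}

Weakly $\Delta_p^H$-harmonic functions are $C^1$ \cite{Tol84}. If $-\Delta_p^Hv\le f$ in $B_{2t}(x)$ and $\gamma>0$, then by \cite{Ser64,Tru67}
\begin{equation}\label{eq_sup}
\sup_{B_t(x)}v\le C_\gamma\Big(t^{-N}\int_{B_{2t}(x)}v_+^\gamma\Big)^{1/\gamma}+C_\gamma\big(t^p\|f\|_{L^\infty(B_{2t}(x))}\big)^{1/(p-1)}.
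\end{equation}
This also holds for the reflected norm $H(-\,\cdot)$. If $0\le f\in L^{p_*}$, $v=\cG f$ and $0<\gamma<N/\alpha$, then
\begin{equation}\label{eq_wh}
\Big(t^{-N}\int_{B_{2t}(x)}v^\gamma\Big)^{1/\gamma}\le C_\gamma\essinf_{B_t(x)}v,\qquad\int_{B_t(x)}f\le Ct^{N-p}\Big(\essinf_{B_t(x)}v\Big)^{p-1}.
\end{equation}
The first bound is the weak Harnack inequality \cite{Tru67}. The second follows from \cite{KM94} when $H$ is even, and is \cite[Lemma 2.9]{Le26} in general. That lemma is stated for continuous $v$, with $v(x)$ on the right. Its proof, applied to $v+k$ with $k\downarrow0$, gives the form above.

\subsection{Almost solutions}

\begin{definition}\label{def_almost}
Let $\varepsilon>0$. A function $0\le u\in D^{1,p}$ is an \emph{$\varepsilon$-solution} if $-\Delta_p^Hu=u^q-\dv F+g$ for some $F\in L^{p'}$ and $g\in L^{p_*}$ with
\[
\|F\|_{p'}^{p'}+\|g\|_{p_*}^{p'}+\int\big(|F||\nabla u|+|g|\,u\big)\le\varepsilon .
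\]
\end{definition}

This notion is invariant under the symmetries $u\mapsto\lambda^au(x_0+\lambda\,\cdot)$. By the Hahn--Banach theorem one may take $g=0$ and $\|F\|_{p'}=\delta(u)$. Therefore
\begin{equation}\label{eq_deltaeps}
\text{if }0<\delta(u)\le1,\text{ then $u$ is an $\varepsilon$-solution with }\varepsilon=(1+\|\nabla u\|_p)\,\delta(u).
\end{equation}

\begin{lemma}\label{lem_local}
There is a structural $\mu_0>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item An $\varepsilon$-solution with $\int u^{p^*}\le\mu_0$ has $E(u)\le2\varepsilon$.
\item Let $B=B_t(x)$ and $0\le\kappa\le1$. Let $0\le W\in W^{1,p}(B)$ satisfy
\begin{equation}\label{eq_local}
-\Delta_p^HW=\kappa W^q-\dv F+g\quad\text{in }B,\qquad\kappa^{N/p}\int_BW^{p^*}\le\mu_0,
\end{equation}
and put $b=\|F\|_{L^{p'}(B)}+\|g\|_{L^{p_*}(B)}$. Then for every $\gamma>0$
\[
\|\nabla W\|_{L^p(B_{t/2}(x))}+\|W\|_{L^{p^*}(B_{t/2}(x))}\le C_\gamma t^a\Big(t^{-N}\int_BW^\gamma\Big)^{1/\gamma}+C_\gamma b^{1/(p-1)}.
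\]
\item Let $W_n\ge0$ satisfy \eqref{eq_local} with $\kappa_n\to\kappa$ and $b_n\to0$, and be bounded in $L^\gamma(B)$ for some $\gamma>0$. Then a subsequence converges strongly in $W^{1,p}_{\rm loc}(B)$ to a solution of $-\Delta_p^HW=\kappa W^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Testing with $u$ and using the Sobolev inequality gives $E(u)\le C\mu_0^{p/N}E(u)+\varepsilon$.

(ii) Test with $\eta^pW$, where $\eta\in C_c^\infty(B)$ and $0\le\eta\le1$. The term $\kappa\int\eta^pW^{p^*}\le\mu_0^{p/N}\|\eta W\|_{p^*}^p$ can be absorbed when $\mu_0$ is small. Young's inequality then gives
\begin{equation}\label{eq_cacc}
\|\nabla(\eta W)\|_p+\|\eta W\|_{p^*}\le C\|W\nabla\eta\|_p+Cb^{1/(p-1)}.
\end{equation}
This proves the claim for $\gamma\ge p$. For $\gamma<p$, interpolate $L^p$ between $L^\gamma$ and $L^{p^*}$, and absorb the $L^{p^*}$ norm by the standard iteration on concentric balls.

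(iii) By (ii), a subsequence converges to some $W$ weakly in $W^{1,p}_{\rm loc}(B)$ and strongly in $L^p_{\rm loc}(B)$. By Lions' lemma \cite[Lemma I.1]{Lio85}, the measures $W_n^{p^*}dx$ converge locally to $W^{p^*}dx$ plus a sum of atoms. Apply \eqref{eq_cacc} with $\eta=\chi_s(\cdot-y)$, and let $n\to\infty$ and then $s\to0$. Since $\|W\nabla\eta\|_p\le C\|W\|_{L^{p^*}(B_{2s}(y))}$, there is no atom at $y$. Hence $W_n\to W$ in $L^{p^*}_{\rm loc}(B)$. Testing with $\eta(W_n-W)$ now gives $\int\eta\,(A(\nabla W_n)-A(\nabla W))\cdot\nabla(W_n-W)\to0$ for each cutoff $\eta$. By \eqref{eq_mono}, and H\"older's inequality if $p<2$, the gradients converge strongly.
\end{proof}

\subsection{A Hardy inequality for the relative energy}\label{subsec_hardy}

Let $v=\cG f$ with $0\le f\in L^{p_*}$ and $f\not\equiv0$. By \eqref{eq_wh}, $v$ is locally bounded below by positive constants. For $z\in D^{1,p}$ put
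\[
\cE_v(z)=\int\ee(\nabla v,\nabla z),\qquad\theta=\frac{|z|}{v+|z|},\qquad\zeta=\frac{z^2}{v+|z|}.
\]

\begin{lemma}\label{lem_hardy}
One has $\displaystyle\int f\zeta+\int\theta^2|\nabla v|^p+\|\zeta\|_{p^*}^p\le C\cE_v(z)$.
\end{lemma}

\begin{proof}
By the chain rule, $\zeta\in D^{1,p}$ and
\begin{equation}\label{eq_gradzeta}
\nabla\zeta=(2\theta-\theta^2)\nabla|z|-\theta^2\nabla v.
\end{equation}
Testing the equation for $v$ with $\zeta$ gives
\[
\int f\zeta+\int\theta^2H(\nabla v)^p\le C\int\theta|\nabla v|^{p-1}|\nabla z|.
\]
Where $|\nabla z|\le|\nabla v|$, the last integrand is at most $\eta\theta^2|\nabla v|^p+C\eta^{-1}\ee(\nabla v,\nabla z)$ for any $\eta>0$. Elsewhere it is at most $|\nabla z|^p\le C\ee(\nabla v,\nabla z)$. Taking $\eta$ small bounds the first two terms of the statement. The same two cases in \eqref{eq_gradzeta} give $|\nabla\zeta|^p\le C\theta^2|\nabla v|^p+C\ee(\nabla v,\nabla z)$. The Sobolev inequality then bounds the third term.
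\end{proof}

\begin{lemma}\label{lem_pairing}
Let $u$ be an $\varepsilon$-solution with data $F,g$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $v$ and $z$ are as above and $u=v+z$ on an open set $\Omega$, then
\[
\int_\Omega|F|\big(|\nabla v|+|\nabla z|\big)+\int_\Omega|g|\big(v+|z|\big)\le C\varepsilon+C\varepsilon^{1/p'}\cE_v(z)^{1/p}.
\]
\item If $u\not\equiv0$ and $v=\cG(u^q)$, there is $\zeta\ge0$ with $\|\zeta\|_{p^*}^p\le C\varepsilon$ and
\[
|u-v|\le\eta v+(1+\eta^{-1})\zeta\qquad\text{for all }\eta>0.
\]
In particular $u\le2v+2\zeta$ and $v\le2u+6\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Where $|\nabla z|\le|\nabla v|/2$ we have $|\nabla v|+|\nabla z|\le3|\nabla u|$. Elsewhere this sum is at most $C\ee(\nabla v,\nabla z)^{1/p}$. In the same way $v+|z|\le3u+9\zeta$ on $\Omega$. Now use H\"older's inequality and Lemma \ref{lem_hardy}.

(ii) Let $z=u-v$. By \eqref{eq_mono} and (i), $c\,\cE_v(z)\le\cR(u)[z]\le C\varepsilon+C\varepsilon^{1/p'}\cE_v(z)^{1/p}$. So $\cE_v(z)\le C\varepsilon$, and Lemma \ref{lem_hardy} bounds $\zeta$. Where $|z|>\eta v$ we have $|z|\le(1+\eta^{-1})\zeta$.
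\end{proof}

\section{Nondegeneracy and coercivity at the bubble}\label{sec_linear}

\subsection{The linearized operator}

Put $\cA=DA(\nabla U)$, $w=|U'(r)|^{p-2}\simeq|\nabla U|^{p-2}$, and
\[
\cB(\psi,\varphi)=\int\big(\cA\nabla\psi\cdot\nabla\varphi-qU^{q-1}\psi\varphi\big).
\]
For $r\le1$ we have $w\simeq r^{2-p'}$. For $r\ge1$ we have
\[
w\simeq r^{\alpha+2-N},\qquad U^{q-1}\simeq r^{\alpha-N-p'},\qquad|\nabla U|^p\simeq r^{-\alpha-N}.
\]
In particular $r^2U^{q-1}/w$ is bounded, and it tends to $0$ both at $0$ and at infinity. Let $\cH$ be the Hilbert space of all $\psi\in W^{1,2}_{\rm loc}(\R^N\setminus\{0\})$ with
\[
\|\psi\|_\cH^2=\int\big(w|\nabla\psi|^2+(1+r)^{\alpha-N}\psi^2\big)<\infty.
\]
The class $\cC$ of functions in $C_c^\infty(\R^N)$ which are constant near $0$ is dense in $\cH$. Indeed, the weight allows us to cut off at infinity. Near $0$ we replace $\psi$ by $\chi_t\psi_t+(1-\chi_t)\psi$, where $\psi_t$ is the mean of $\psi$ on $B_{2t}\setminus B_t$, use the Poincar\'e inequality on this annulus, and mollify. The class $\cC$ is also dense in $D^{1,p}$.

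Let $Z=Z_0=aU+x\cdot\nabla U$ and $Z_j=\partial_jU$ for $1\le j\le N$. These functions are linearly independent and belong to $\cH$. Moreover $|Z|\le CU$ and $|\nabla Z|\le C|\nabla U|$. The identity $\cA\nabla U=(p-1)A(\nabla U)$, and differentiation of the equation for $\lambda^aU(\lambda\,\cdot)$ at $\lambda=1$, give
\begin{equation}\label{eq_BU}
\cB(U,\varphi)=-(p^*-p)\int U^q\varphi,\qquad\cB(Z,\varphi)=0
\end{equation}
for $\varphi\in\cC$. By density they hold for $\varphi\in\cH$ and for $\varphi\in D^{1,p}$.

Write $x=ry$ with $y\in\Sigma=\partial\cW_1$. Then $dx=r^{N-1}dr\,d\mathfrak m(y)$, where $d\mathfrak m=|\nabla r|^{-1}dS$. We have
\[
\cA=w\Big[(p-1)\frac xr\otimes\frac xr+D^2H(-\nabla r)\Big],\qquad D^2H(-\nabla r)\nabla r=0.
\]
It follows that
\begin{equation}\label{eq_polar}
\cA\nabla\psi\cdot\nabla\psi=w\big[(p-1)(\partial_r\psi)^2+r^{-2}\Gamma(\psi(r\,\cdot))\big],\qquad\Gamma(Y)=D^2H(-\nabla r)\nabla_\Sigma Y\cdot\nabla_\Sigma Y.
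\end{equation}
The form $\int\Gamma\,d\mathfrak m$ is, up to normalization, the Dirichlet form of the Hilbert--Brunn--Minkowski operator of the convex body $\overline{\cW_1}$. Hilbert's theorem on its spectrum (see \cite[Section 5]{KoM22}) states that
\begin{equation}\label{eq_hilbert}
\int_\Sigma\Gamma(Y)\,d\mathfrak m\ge(N-1)\int_\Sigma Y^2d\mathfrak m\qquad\text{if }Y\in W^{1,2}(\Sigma)\text{ and }\int_\Sigma Y\,d\mathfrak m=0,
\end{equation}
with equality exactly when $Y=e\cdot\nabla r$ for some $e\in\R^N$. We write $\bar\psi(r)$ for the $\mathfrak m$-mean of $\psi(r\,\cdot)$.

\begin{lemma}\label{lem_nondeg}
Let $\Lambda=(p^*-p+1)/m$. Then $\cB(\psi,\psi)+\Lambda(\int U^q\psi)^2\ge0$ for all $\psi\in\cH$. If equality holds, then $\psi\in\operatorname{span}\{Z_0,\dots,Z_N\}$.
\end{lemma}

\begin{proof}
The bubble minimizes $E(v)/\|v\|_{p^*}^p$ among nonnegative functions \cite{CNV04,CFR20}. The second variation along $U+t\psi$ gives $\cB(\psi,\psi)\ge0$ for $\psi\in\cC$ with $\int U^q\psi=0$. By density this holds for all such $\psi\in\cH$. Write a general $\psi$ as $tU+\psi_1$ with $\int U^q\psi_1=0$. By \eqref{eq_BU}, the expression in the statement equals $mt^2+\cB(\psi_1,\psi_1)\ge0$. If it vanishes, then $t=0$ and $\cB(\psi,\cdot)=0$ on $\cH$. By \eqref{eq_polar}, both $\bar\psi$ and $\varphi=\psi-\bar\psi$ then lie in the kernel of $\cB$.

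The profiles $\bar\psi$ and $Z$ solve the same linear ordinary differential equation, so $r^{N-1}w(\bar\psi'Z-\bar\psi Z')$ is constant. For a radial cutoff $\eta$ equal to $1$ near $0$,
\[
0=\cB(\bar\psi,\eta Z)-\cB(Z,\eta\bar\psi)=(p-1)\int w\,\eta'\,(\bar\psi'Z-\bar\psi Z').
\]
So the constant is zero, and $\bar\psi$ is a multiple of $Z$.

Differentiating the radial equation for $U$ shows that $f=-U'>0$ satisfies
\[
-(p-1)r^{1-N}(r^{N-1}wf')'+(N-1)r^{-2}wf=qU^{q-1}f.
\]
Multiply by $\varphi^2/f$ and integrate by parts along rays. This is justified by cutoffs, because $|f'/f|\le C/r$ and, by \eqref{eq_hilbert}, $\int w\varphi^2r^{-2}<\infty$. We obtain
\[
0=\cB(\varphi,\varphi)=(p-1)\int wf^2\big(\partial_r(\varphi/f)\big)^2+\int\frac w{r^2}\big[\Gamma(\varphi(r\,\cdot))-(N-1)\varphi^2\big].
\]
Both integrals are nonnegative, so both vanish. Hence $\varphi=f(r)\,e\cdot\nabla r=-e\cdot\nabla U$ for some $e\in\R^N$.
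\end{proof}

\subsection{Nonlinear coercivity}

Fix $h_0,\dots,h_N\in C_c^\infty(\R^N\setminus\{0\})$ such that $(\int h_jZ_k)_{j,k}$ is the identity matrix. We call $z\in D^{1,p}$ \emph{admissible} if $U+z\ge0$ and $\int h_jz=0$ for all $j$. In this section and the next, $\cE=\cE_U$, and $\theta$ and $\zeta$ are formed with $v=U$. By H\"older's inequality, $\cE(z)\to0$ as $\|\nabla z\|_p\to0$, and
\begin{equation}\label{eq_Elower}
\|\nabla z\|_p^{\max\{2,p\}}\le C\cE(z)\qquad\text{if }\|\nabla z\|_p\le1.
\end{equation}

\begin{lemma}\label{lem_mod}
If $u_n\to U$ in $L^1_{\rm loc}(\R^N)$, there are $(x_n,\lambda_n)\to(0,1)$ such that, for large $n$ and all $j$, $\int h_j\,\big(\lambda_n^au_n(x_n+\lambda_n\cdot)-U\big)=0$.
\end{lemma}

\begin{proof}
As functions of $(x,\lambda)$, these integrals converge in $C^1$ near $(0,1)$ to the ones formed with $U$. The limit map vanishes at $(0,1)$, and its differential there is invertible. Apply the inverse function theorem.
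\end{proof}

\begin{proposition}\label{prop_coercive}
There is a structural $\eta_0\in(0,1]$ such that every admissible $z$ with $\|\nabla z\|_p\le\eta_0$ satisfies
\[
c\,\cE(z)\le\cR(U+z)[z]+\Lambda\Big(\int U^qz\Big)^2.
\]
\end{proposition}

\begin{proof}
Otherwise there are admissible $z_n\to0$ in $D^{1,p}$ with $e_n=\cE(z_n)^{1/2}>0$ and
\begin{equation}\label{eq_contra}
\int\big(A(\nabla U+\nabla z_n)-A(\nabla U)\big)\cdot\nabla z_n-\int\big((U+z_n)^q-U^q\big)z_n+\Lambda\Big(\int U^qz_n\Big)^2\le\frac{e_n^2}n .
\end{equation}
Note that $e_n\to0$. Put $\psi_n=z_n/e_n$. We pass to subsequences without comment.

\emph{Step 1: the limit.} Let $S_n=\{|\nabla z_n|\le e_n^{1/2}|\nabla U|\}$. The fields $1_{S_n}\nabla\psi_n$ are bounded in $L^2(w\,dx)$. Outside $S_n$ we have $\ee(\nabla U,\nabla z_n)\ge ce_n^{1/2}|\nabla U|^{p-1}|\nabla z_n|$, so $(1-1_{S_n})\nabla\psi_n\to0$ in $L^1_{\rm loc}(\R^N\setminus\{0\})$. Since $|z_n|\le(2U\zeta_n)^{1/2}+2\zeta_n$,
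\begin{equation}\label{eq_dom}
|\psi_n|\le U+C\zeta_n/e_n^2 .
\end{equation}
By Lemma \ref{lem_hardy}, $\psi_n$ is therefore bounded in $W^{1,1}_{\rm loc}(\R^N\setminus\{0\})$. Thus $\psi_n\to\psi$ almost everywhere and in $L^1_{\rm loc}(\R^N\setminus\{0\})$, and $1_{S_n}\nabla\psi_n\rightharpoonup\nabla\psi$ in $L^2(w\,dx)$. Almost everywhere, $\zeta_n/e_n^2\to\psi^2/U$ and $\theta_n/e_n\to|\psi|/U$. Lemma \ref{lem_hardy} and Fatou's lemma give $\psi\in\cH$. Also $\int h_j\psi=0$ for all $j$.

\emph{Step 2: $U^q\zeta_n/e_n^2$ converges in $L^1(\R^N)$.} On each ball $B_L$,
\[
|x|^{1/2}\theta_n|\nabla z_n|\le C_L\big(\ee(\nabla U,\nabla z_n)+\theta_n^2\big).
\]
If $p\ge2$ or $|\nabla z_n|\le|\nabla U|$, this holds because $\ee(\nabla U,\nabla z_n)\ge cw|\nabla z_n|^2\ge c_L|x||\nabla z_n|^2$. In the remaining case use $\theta_n|\nabla z_n|\le|\nabla z_n|^p+\theta_n^{p'}$ and $p'>2$. Since $\theta_n^2\le\zeta_n/U$, Lemma \ref{lem_hardy} and \eqref{eq_gradzeta} give
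\[
\int_{B_L}\big(|x|^{1/2}|\nabla\zeta_n|+\zeta_n\big)\le C_Le_n^2 .
\]
Hence $\zeta_n/e_n^2$ converges in $L^1_{\rm loc}(\R^N\setminus\{0\})$. Integrating $\chi\zeta_n$ against $\dv(|x|^{-1/2}x)=(N-\frac12)|x|^{-1/2}$ gives $\int_{B_1}|x|^{-1/2}\zeta_n\le Ce_n^2$, so no mass concentrates at $0$. Finally, $U^q\zeta_n\le C\theta_n^2U^{p^*}+C\zeta_n^{p^*}$, and $U^{p^*}\le C|x|^{-p'}|\nabla U|^p$ for $|x|\ge1$. Lemma \ref{lem_hardy} gives, for $L\ge1$,
\[
\int\zeta_n^{p^*}\le Ce_n^{2p^*/p}=o(e_n^2),\qquad\int_{\{|x|>L\}}U^q\zeta_n\le\big(CL^{-p'}+o(1)\big)e_n^2 .
\]
This proves the claim.

\emph{Step 3: conclusion.} We have $0\le((U+z_n)^q-U^q)z_n\le C(U^q\zeta_n+\zeta_n^{p^*})$. By Step 2, \eqref{eq_dom} and generalized dominated convergence,
\[
e_n^{-2}\int\big((U+z_n)^q-U^q\big)z_n\to q\int U^{q-1}\psi^2,\qquad\int U^q\psi_n\to\int U^q\psi .
\]
The first integrand in \eqref{eq_contra} is nonnegative, and on $S_n$ it equals $(1+o(1))\cA\nabla z_n\cdot\nabla z_n$ uniformly. Divide \eqref{eq_contra} by $e_n^2$. Weak lower semicontinuity gives $\cB(\psi,\psi)+\Lambda(\int U^q\psi)^2\le0$. By Lemma \ref{lem_nondeg} and $\int h_j\psi=0$, we get $\psi=0$. Then \eqref{eq_contra} shows that its first integral is $o(e_n^2)$, contrary to \eqref{eq_mono}.
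\end{proof}

For $u=U+z\ge0$ put $\cN=\cN(\nabla U,\nabla z)$ and $\cN_0=u^q-U^q-qU^{q-1}z$. Since $\cR(U)=0$,
\begin{equation}\label{eq_expand}
\cR(u)[\varphi]=\cB(\varphi,z)+\int\cN\cdot\nabla\varphi-\int\cN_0\varphi
\end{equation}
for every $\varphi\in D^{1,p}$ for which the integrals converge. Separating the cases $|z|\le U/2$ and $|z|>U/2$, we find
\begin{equation}\label{eq_N0}
|\cN_0|\le CU^{q-1}\zeta\quad\text{if }q\le1,\qquad|\cN_0|\le C(U^{q-1}\zeta+\zeta^q)\quad\text{if }q>1.
\end{equation}

\begin{corollary}\label{cor_tests}
After decreasing $\eta_0$, the following holds. If $z$ is admissible, $\|\nabla z\|_p\le\eta_0$ and $u=U+z$, then
\[
|\cR(u)[Z]|\le C\cE(z),\qquad\Big|\int U^qz\Big|\le C|\cR(u)[U]|+C\cE(z),\qquad\cE(z)\le C|\cR(u)[z]|+C\,\cR(u)[U]^2 .
\]
\end{corollary}

\begin{proof}
Take $\varphi=Z$ or $\varphi=U$ in \eqref{eq_expand}. By \eqref{eq_N}, \eqref{eq_N0} and Lemma \ref{lem_hardy}, the last two terms are bounded by $C\cE(z)+C\int(U^q\zeta+\zeta^{p^*})\le C\cE(z)$. With \eqref{eq_BU} this gives the first two estimates. Insert the second in Proposition \ref{prop_coercive} and absorb $\cE(z)^2$ to get the third.
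\end{proof}

\section{Almost solutions near one bubble}\label{sec_one}

For $p<2$, H\"older's inequality gives $\|\nabla\varphi\|_p\le C\|\varphi\|_\cH$ on $\cC$, so $\cH$ embeds in $D^{1,p}$. Put $\bar p=p^*/(p-1)$, so that $1/\bar p=1/p'-(p-1)/N$.

\begin{lemma}[The dual problem]\label{lem_dual}
Let $1<p<2$ and let $G\in L^{p'}(\R^N;\R^N)$ with $\|G\|_{p'}\le1$. There are $\psi\in\cH$ and $c_*\in\R$ such that
\[
|c_*|+\|\psi\|_\cH+\|w\nabla\psi\|_{p'}+\|U^{p-2}\psi\|_{\bar p}+\|U^{q-1}\psi\|_{p_*}\le C,
\]
and $\cB(\psi,z)=\int G\cdot\nabla z+c_*\int U^qz$ for every admissible $z$.
\end{lemma}

\begin{proof}
\emph{Step 1: existence.} Let $\cH_0=\{\varphi\in\cH:\int h_j\varphi=0\text{ for all }j\}$. Apply Proposition \ref{prop_coercive} and Lemma \ref{lem_hardy} to $z=t\varphi$ with $\varphi\in\cC\cap\cH_0$, and let $t\to0$. By density,
\[
\cB(\varphi,\varphi)+\Lambda\Big(\int U^q\varphi\Big)^2\ge c\|\varphi\|_\cH^2\qquad(\varphi\in\cH_0).
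\]
The Lax--Milgram theorem gives $\psi\in\cH_0$ and $h=c_*U^q+\sum c_jh_j$, with $\|\psi\|_\cH+|c_*|+\sum|c_j|\le C$, such that
\begin{equation}\label{eq_dual}
\cB(\psi,\varphi)=\int G\cdot\nabla\varphi+\int h\varphi\qquad(\varphi\in\cH).
\end{equation}
It remains to prove
\begin{equation}\label{eq_goal}
\|w\nabla\psi\|_{p'}+\|U^{p-2}\psi\|_{\bar p}\le C.
\end{equation}
Indeed, $U^{p^*-p}\in L^{N/p}$ and $p/N+1/\bar p=1/p_*$, so \eqref{eq_goal} bounds $\|U^{q-1}\psi\|_{p_*}$. Then \eqref{eq_dual} extends by density to all $\varphi\in D^{1,p}$. A function in $L^{p_*}$ is the divergence of a field in $L^{p'}$ of controlled norm. In proving \eqref{eq_goal} we may therefore assume $h=0$ and $\|G\|_{p'}\le C$.

\emph{Step 2: the radial part near the origin.} Radial test functions in \eqref{eq_dual} give
\[
(p-1)w\bar\psi'(r)=\overline{G\cdot\nabla r}-r^{1-N}\int_0^rqU^{q-1}\bar\psi\,t^{N-1}dt .
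\]
On $\cW_2$ we have $w\ge c$, so $\bar\psi\in W^{1,2}(\cW_2)$. If $\bar\psi$ is bounded in $L^s(\cW_2)$ for some $2\le s\le p'$, then so is the right-hand side, by Hardy's inequality for averages. Hence $\bar\psi$ is bounded in $W^{1,s}(\cW_2)$. After finitely many uses of the Sobolev embedding we get
\[
\|w\bar\psi'\|_{L^{p'}(\cW_2)}+\|\bar\psi\|_{L^{\bar p}(\cW_2)}\le C .
\]
Multiply $\bar\psi$ by a radial cutoff supported in $\cW_2$ and equal to $1$ on $\cW_1$. The product satisfies \eqref{eq_goal}. Subtracting it from $\psi$ changes $G$ by a field bounded in $L^{p'}$. So we may assume that $\psi$ belongs to $\cH'=\{\varphi\in\cH:\bar\varphi=0\text{ for }r\le1\}$.

\emph{Step 3: Hardy inequalities at both ends.} Let $\varphi\in\cH'$. By \eqref{eq_hilbert}, $\int w\varphi^2r^{-2}<\infty$. Put $\varsigma=\frac r2(\log(r^{N-2}w))'$. Expanding $\int w(\partial_r\varphi+\varsigma\varphi/r)^2\ge0$ and integrating by parts along rays gives
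\[
\int w(\partial_r\varphi)^2\ge\int(\varsigma^2+r\varsigma')\frac{w\varphi^2}{r^2}.
\]
The formula for $U$ shows that $\varsigma\to(N-p')/2$ as $r\to0$, that $\varsigma\to\alpha/2$ as $r\to\infty$, and that $r\varsigma'\to0$ at both ends. For $r\le1$ we also use \eqref{eq_hilbert} and the identity
\[
\Big(\frac{N-p'}2\Big)^2+\frac{N-1}{p-1}=\Big(\frac{N+p'-2}2\Big)^2 .
\]
Define $\tau=(N+p'-2)/2$ for $r\le1$ and $\tau=\alpha/2$ for $r>1$. Apply these bounds to all but a small fraction of the form \eqref{eq_polar}, and recall that $r^2U^{q-1}/w\to0$ at both ends. For each small $\eta>0$ we find a compact annulus $\mathcal K\subset\R^N\setminus\{0\}$ such that, for all $\varphi\in\cH'$,
\begin{equation}\label{eq_ends}
\cB(\varphi,\varphi)-(p-1)\int(\tau-\eta)^2\frac{w\varphi^2}{r^2}\ge c_\eta\int w\Big(|\nabla\varphi|^2+\frac{\varphi^2}{r^2}\Big)-C_\eta\int_{\mathcal K}\varphi^2 .
\end{equation}

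\emph{Step 4: weighted estimates.} Let $\omega=r^{N/p'-N/2}w^{1/2}$. The function $r\omega'/\omega$ is bounded. It tends to $N/p'-(N+p'-2)/2$ at $0$ and to $\alpha/2-a$ at infinity. Both limits are smaller than the corresponding value of $\tau$ in absolute value. Fix $\eta$, and enlarge $\mathcal K$, so that $|r\omega'/\omega|\le\tau-2\eta$ outside $\mathcal K$. For $k\in\mathbb Z$ and $n\ge1$ put
\[
\vartheta=\min\big\{n,\ \omega\,\min(2^{-k}r,2^k/r)^{\eta}\big\}.
\]
Then $|r\vartheta'/\vartheta|\le\tau-\eta$ outside $\mathcal K$, and $\vartheta\psi$ and $\vartheta^2\psi$ belong to $\cH'$. By \eqref{eq_polar},
\[
\cB(\psi,\vartheta^2\psi)=\cB(\vartheta\psi,\vartheta\psi)-(p-1)\int w(\vartheta')^2\psi^2 .
\]
Combining this with \eqref{eq_dual}, \eqref{eq_ends} and Young's inequality yields
\[
\int\vartheta^2w\Big(|\nabla\psi|^2+\frac{\psi^2}{r^2}\Big)\le C\int\frac{\vartheta^2|G|^2}{w}+C2^{-2\eta|k|}.
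\]
Put $S_k=\{2^k\le r<2^{k+1}\}$, $\gamma_k=\|G\|_{L^{p'}(S_k)}$ and $y_k^2=\int_{S_k}\omega^2w(|\nabla\psi|^2+r^{-2}\psi^2)$. Since $p'>2$, H\"older's inequality gives $\int_{S_j}\omega^2|G|^2/w\le C\gamma_j^2$. Letting $n\to\infty$, we obtain
\[
y_k^2\le C\sum_j2^{-2\eta|j-k|}\gamma_j^2+C2^{-2\eta|k|}.
\]
By Young's convolution inequality in $\ell^{p'/2}$, $\sum_ky_k^{p'}\le C$.

\emph{Step 5: local estimates.} Dilate $S_{k-1}\cup S_k\cup S_{k+1}$ to unit size and divide the equation by $w(2^k)$. The principal coefficients are then elliptic and Lipschitz, and the zero-order coefficient is bounded, all uniformly in $k$. The interior $W^{1,p'}$ estimate for linear equations in divergence form gives
\[
X_k:=\|w\nabla\psi\|_{L^{p'}(S_k)}+\|w\psi/r\|_{L^{p'}(S_k)}\le C\sum_{|j-k|\le1}(y_j+\gamma_j).
\]
The Sobolev embedding on $S_k$ gives $\|r^{p-2}w\psi\|_{L^{\bar p}(S_k)}\le CX_k$. Moreover $U^{p-2}\le Cr^{p-2}w$, because $r|U'|\le CU$ and $p<2$. Since $\bar p\ge p'$, summing over $k$ proves \eqref{eq_goal}.
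\end{proof}

\begin{proposition}\label{prop_one}
Let $z$ be admissible with $\|\nabla z\|_p\le\eta_0$. If $u=U+z$ is an $\varepsilon$-solution with $\varepsilon\le1$, then
\[
\|\nabla z\|_p^p+|E(u)-m|\le C\varepsilon .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem_pairing}(i), both $|\cR(u)[z]|$ and $|\cR(u)[U]|$ are at most $C\varepsilon+C\varepsilon^{1/p'}\cE(z)^{1/p}$, and this quantity is bounded. Corollary \ref{cor_tests} and Young's inequality give $\cE(z)\le C\varepsilon$, and then
\begin{equation}\label{eq_allsmall}
\cE(z)+\Big|\int U^qz\Big|+\int|F||\nabla U|+\int|g|U\le C\varepsilon .
\end{equation}
By \eqref{eq_mono}, $|E(u)-m|\le p|\int U^qz|+C\cE(z)\le C\varepsilon$. If $p\ge2$, \eqref{eq_Elower} finishes the proof.

Let $p<2$. Choose $G$ with $\|G\|_{p'}\le1$ and $\int G\cdot\nabla z=\|\nabla z\|_p$, and let $\psi$ be given by Lemma \ref{lem_dual}. By \eqref{eq_expand} and \eqref{eq_allsmall},
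\[
\|\nabla z\|_p\le C\varepsilon+C\|\cN/w\|_p+C\|F/w\|_p+\int|\cN_0||\psi|+\int|g||\psi| .
\]
We show that each term is at most $C\varepsilon^{1/p}$. For $\cN$ this is \eqref{eq_N}. For $F$, the inequality $t^p\le t+t^{p'}$ with $t=|F|/|\nabla U|^{p-1}$ gives $|F/w|^p\le C(|F||\nabla U|+|F|^{p'})$. For $\cN_0$, \eqref{eq_N0} and the bounds on $\|U^{q-1}\psi\|_{p_*}$ and $\|\psi\|_{p^*}$ give $\int|\cN_0||\psi|\le C\|\zeta\|_{p^*}$, and Lemma \ref{lem_hardy} applies. Finally, by H\"older's inequality,
\[
\int|g||\psi|\le\Big(\int|g|U\Big)^{2-p}\|g\|_{p_*}^{p-1}\|U^{p-2}\psi\|_{\bar p}\le C\varepsilon^{2-p+(p-1)/p'}=C\varepsilon^{1/p}.\qedhere
\]
\end{proof}

\section{First contact for almost solutions}\label{sec_contact}

We now show that, around its most concentrated bubble, an $\varepsilon$-solution decays like the fundamental solution at all radii much smaller than $\varepsilon^{-1/\alpha}$. No bound on the total energy is assumed.

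In this section $u_n$ are $\varepsilon_n$-solutions with data $F_n,g_n$, and $\varepsilon_n\to0$. We assume that, for some fixed $\ell>0$,
\begin{equation}\label{eq_setting}
u_n\to U\ \text{ in }W^{1,p}_{\rm loc}(\R^N),\qquad\int h_j(u_n-U)=0\ \ (0\le j\le N),\qquad\sup_x\int_{B_\ell(x)}u_n^{p^*}\le\mu_0 .
\end{equation}
Constants may depend on the sequence, but not on $n$. Put
\[
\Theta_n(t)=t^{\alpha/p}\|u_n\|_{L^{p^*}(B_t\setminus B_{t/2})},\qquad\Theta_*=1+\|\Phi\|_{L^{p^*}(B_1\setminus B_{1/2})}.
\]

\begin{lemma}\label{lem_dyadic}
Suppose that $T_n\to\infty$, $\varepsilon_nT_n^\alpha\le1$, and $\Theta_n\le\Theta_*$ on $[1,T_n]$. There is $L_0$ such that for $L_0\le t\le T_n/4$
\[
\int_{B_{2t}\setminus B_t}\big(|\nabla u_n|^p+t^{-p}u_n^p\big)\le Ct^{-\alpha},\qquad\int_{B_{2t}\setminus B_t}u_n^q\le Ct^{-p'}.
\]
If $t_n\to\infty$ and $t_n\le T_n/4$, then $\chi_{t_n}u_n\to U$ in $D^{1,p}$ and $\int\chi_{t_n}u_n^q\to M$.
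\end{lemma}

\begin{proof}
The terms without a gradient are bounded by H\"older's inequality. If $L_0$ is large, then $\int_{B_{4t}\setminus B_{t/2}}u_n^{p^*}\le\mu_0$. Lemma \ref{lem_local}(ii) and a covering then bound the gradient term by $Ct^{-\alpha}+C\varepsilon_n\le Ct^{-\alpha}$. These bounds are summable over dyadic $t$, so the last assertions follow from the local convergence.
\end{proof}

\begin{proposition}[First contact]\label{prop_contact}
If $R_n\to\infty$ and $\varepsilon_nR_n^\alpha\to0$, then $\Theta_n<\Theta_*$ on $[1,R_n]$ for all large $n$.
\end{proposition}

\begin{proof}
Suppose not. Since $U\le\Phi$, the local convergence gives $\Theta_n<\Theta_*$ on each fixed interval $[1,L]$ for large $n$. Along a subsequence there are therefore $\rho_n\le R_n$ with
\[
\rho_n\to\infty,\qquad\Theta_n\le\Theta_*\text{ on }[1,\rho_n],\qquad\Theta_n(\rho_n)=\Theta_*.
\]
Put $v_n=\cG(u_n^q)$ and
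\[
W_n=\rho_n^\alpha u_n(\rho_n\cdot),\qquad V_n=\rho_n^\alpha v_n(\rho_n\cdot),\qquad\kappa_n=\rho_n^{-p'}.
\]
This rescaling multiplies $\|\nabla\cdot\|_p^p$ and $\|\cdot\|_{p^*}^p$ by $\rho_n^\alpha$. We have $V_n=\cG(\kappa_nW_n^q)$ and
\[
-\Delta_p^HW_n=\kappa_nW_n^q-\dv\tilde F_n+\tilde g_n,\qquad\|\tilde F_n\|_{p'}^{p'}+\|\tilde g_n\|_{p_*}^{p'}\le\varepsilon_n\rho_n^\alpha\to0 .
\]
For every measurable set $S$,
\[
\kappa_n\int_SW_n^q=\int_{\rho_nS}u_n^q,\qquad\kappa_n^{N/p}\int_SW_n^{p^*}=\int_{\rho_nS}u_n^{p^*}.
\]
By Lemma \ref{lem_pairing}(ii) there are $\zeta_n\to0$ in $L^{p^*}(\R^N)$ with
\begin{equation}\label{eq_WV}
|W_n-V_n|\le\eta V_n+(1+\eta^{-1})\zeta_n\qquad\text{for all }\eta>0 .
\end{equation}

\emph{Step 1: compactness up to the contact sphere.} The functions $W_n$ are bounded in $L^{p^*}(B_1\setminus B_t)$ for each $t>0$. So Lemma \ref{lem_local}(iii) applies near every point of $B_1\setminus\{0\}$. We show that it also applies near each $y\in\partial B_1$.

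By \eqref{eq_WV}, $V_n$ is bounded in $L^{p^*}(B_1\setminus B_{1/2})$. Hence $\essinf_{B_s(y)}V_n\le Cs^{-a}$ for $0<s<1/4$, and \eqref{eq_wh} gives
\begin{equation}\label{eq_mass}
\int_{B_{s\rho_n}(\rho_ny)}u_n^q\le Cs^{N-p-a(p-1)}=Cs^a .
\end{equation}
By the last condition in \eqref{eq_setting}, Lemma \ref{lem_local}(ii) with $\gamma=q$ applies to $u_n$ on every ball of radius $\ell$. Raise that estimate to the power $p^*$. All the local norms in it are bounded, $p^*>q$, and $p^*/(p-1)\ge p'>p_*$. Therefore
\[
\int_{B_{\ell/2}(x)}u_n^{p^*}\le C\int_{B_\ell(x)}\big(u_n^q+|F_n|^{p'}+|g_n|^{p_*}\big).
\]
Summing over a covering with bounded overlap and using \eqref{eq_mass}, we get
\[
\kappa_n^{N/p}\int_{B_{s/2}(y)}W_n^{p^*}\le Cs^a+o(1).
\]
For a fixed small $s$ and large $n$, this is at most $\mu_0$. By \eqref{eq_wh} and \eqref{eq_WV}, $W_n$ is bounded in $L^\gamma(B_s(y))$ for small $\gamma>0$. So Lemma \ref{lem_local}(iii) applies near $y$.

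Along a subsequence, $W_n\to W$ strongly in $W^{1,p}(B_1\setminus\overline{B_t})$ for each $t>0$. The limit is $\Delta_p^H$-harmonic, hence $C^1$, in $B_1\setminus\{0\}$. Moreover $\|W\|_{L^{p^*}(B_1\setminus B_{1/2})}=\Theta_*$. In particular $W\not\equiv\Phi$.

\emph{Step 2: the constant term at the pole is positive.} By Lemma \ref{lem_pairing}(ii), $v_n\to U$ in $L^{p^*}_{\rm loc}(\R^N)$. Fix $L>1$ and let $k$ be the value of $U$ on $\partial\cW_{L+1}$. The function $k-v_n$ is a subsolution for the reflected norm, and its positive part tends to zero in $L^p(\cW_{L+1})$. By \eqref{eq_sup}, $v_n\ge k-o(1)$ on $\cW_L$. Comparison in $D^{1,p}$ gives $v_n\ge(k-o(1))(L/r)^\alpha$ outside $\cW_L$. By \eqref{eq_WV}, $V_n\to W$ in $L^{p^*}_{\rm loc}(B_1\setminus\{0\})$, so $W\ge kL^\alpha r^{-\alpha}$. Letting $L\to\infty$ gives $W\ge\Phi$.

The bound on $\Theta_n$ and \eqref{eq_sup} give $W\le C\Phi$ near $0$. Testing the equation for $W_n$ with $\chi_t$ and using Lemma \ref{lem_dyadic} gives $\int A(\nabla W)\cdot\nabla\chi_t=M$ for $t\le1/4$. Thus Theorem \ref{thm_Le}(ii) applies. Let $\beta$ and $z_s$ be as there.

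At a point where $W=\Phi$, the two gradients agree and are nonzero. Near such a point $W-\Phi\ge0$ solves a uniformly elliptic linear equation, so it vanishes there by the strong maximum principle. As $B_1\setminus\{0\}$ is connected and $W\not\equiv\Phi$, we conclude that $W>\Phi$. Let $c_0=\min_{\partial B_{1/2}}(W-\Phi)>0$. For $0<\eta<1$ and small $t$, comparison on $B_{1/2}\setminus\overline{B_t}$ gives $W\ge(1-\eta)\Phi+c_0$. Letting $t\to0$ and then $\eta\to0$, we find $\beta\ge c_0>0$.

\emph{Step 3: gluing to the bubble.} Fix $0<s<1/8$. Put $t_n=s\rho_n$ and
\[
\tilde z_n=\chi_{t_n}(u_n-U),\qquad\tilde u_n=U+\tilde z_n,\qquad\cE_n=\cE_U(\tilde z_n).
\]
For large $n$ the function $\tilde z_n$ is admissible, and $\tilde z_n\to0$ in $D^{1,p}$ by Lemma \ref{lem_dyadic}. Let $\varphi$ be one of $\tilde z_n$, $U$, $Z$, and put $\hat\varphi=\chi_{2t_n}\varphi$. We have $\tilde u_n=U$ outside $B_{2t_n}$ and $\tilde u_n=u_n$ on $B_{t_n}$. Hence
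\[
\cR(\tilde u_n)[\varphi]=\cR(\tilde u_n)[\hat\varphi]=\cR(u_n)[\hat\varphi]+\int_{B_{4t_n}\setminus B_{t_n}}\Big[\big(A(\nabla\tilde u_n)-A(\nabla u_n)\big)\cdot\nabla\hat\varphi-(\tilde u_n^q-u_n^q)\hat\varphi\Big].
\]
To estimate $\cR(u_n)[\hat\varphi]=\int(F_n\cdot\nabla\hat\varphi+g_n\hat\varphi)$, use Lemma \ref{lem_pairing}(i) on $B_{t_n}$, with $v=U$ and $z=\tilde z_n$. On the annulus use H\"older's inequality and Lemma \ref{lem_dyadic}. For fixed $s$ this gives
\[
|\cR(u_n)[\hat\varphi]|\le C\varepsilon_n+C\varepsilon_n^{1/p'}\big(\cE_n^{1/p}+t_n^{-\alpha/p}\big)=o\big(\rho_n^{-\alpha}+\cE_n\big).
\]
In the integral over the annulus we rescale by $\rho_n$ and use the strong convergence of Step 1. The zero-order term acquires the factor $\kappa_n$ and disappears. The rescalings of $\tilde z_n$, $U$ and $Z$ converge there to $\chi_s(W-\Phi)$, $\Phi$ and $(a-\alpha)\Phi$. Define
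\begin{gather*}
Y_s=A\big(\nabla\Phi+\nabla(\chi_s(W-\Phi))\big)-A(\nabla W),\\
I_s=\int_{B_{4s}\setminus B_s}Y_s\cdot\nabla\big(\chi_s(W-\Phi)\big),\qquad J_s=\int_{B_{4s}\setminus B_s}Y_s\cdot\nabla(\chi_{2s}\Phi).
\end{gather*}
We have shown that, up to errors $o(1+\rho_n^\alpha\cE_n)$,
\[
\rho_n^\alpha\cR(\tilde u_n)[\tilde z_n]=I_s,\qquad\rho_n^\alpha\cR(\tilde u_n)[U]=J_s,\qquad\rho_n^\alpha\cR(\tilde u_n)[Z]=(a-\alpha)J_s .
\]
Since $\cE_n\to0$ and $\rho_n\to\infty$, the third estimate of Corollary \ref{cor_tests} gives $\limsup\rho_n^\alpha\cE_n\le C|I_s|$. The first estimate then gives
\begin{equation}\label{eq_balance}
|J_s|\le C|I_s|,
\end{equation}
with $C$ independent of $s$.

\emph{Step 4: the constant term vanishes.} By homogeneity,
\[
s^{N-1-\alpha}Y_s(s\,\cdot)=s^{-\alpha}\Big[A\big(\nabla\Phi+s^\alpha\nabla(\chi(\beta+z_s))\big)-A\big(\nabla\Phi+s^\alpha\nabla z_s\big)\Big].
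\]
By Theorem \ref{thm_Le}(ii) and the continuity of $DA$, this converges to $\beta\,DA(\nabla\Phi)\nabla\chi$ in $L^2(B_4\setminus B_1)$ as $s\to0$. Changing variables, we find $I_s=O(s^\alpha)$ and, by \eqref{eq_flux},
\[
J_s\to\beta\int DA(\nabla\Phi)\nabla\chi\cdot\nabla\Phi=(p-1)\beta\int A(\nabla\Phi)\cdot\nabla\chi=(p-1)\beta M .
\]
So \eqref{eq_balance} forces $\beta=0$. This contradicts Step 2.
\end{proof}

\section{Removing a bubble and the proof of Theorem \ref{thm_main}}\label{sec_removal}

When $\int u^{p^*}>\mu_0$, let $\ell(u)\in(0,\infty)$ be the largest $t$ with $\max_x\int_{B_t(x)}u^{p^*}=\mu_0$. If $0\le u'\le u$ and $\ell(u')$ is defined, then $\ell(u')\ge\ell(u)$.

\begin{proposition}\label{prop_remove}
There are structural constants $\varepsilon_*>0$ and $C_0\ge2$ with the following property. Let $u$ be an $\varepsilon$-solution with $\varepsilon\le\varepsilon_*$ and $\int u^{p^*}>\mu_0$. Then there are a bubble $U_{x_0,\lambda}$ and a $C_0\varepsilon$-solution $u'\le u$ such that
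\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|\nabla(u-U_{x_0,\lambda}-u')\|_p^p+|E(u)-m-E(u')|\le C_0\varepsilon$;
\item $C_0^{-1}\ell(u)\le\lambda\le C_0\ell(u)$;
\item $u'=0$ on the ball with center $x_0$ and radius $\lambda(C_0\varepsilon)^{-1/\alpha}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Otherwise there are $\varepsilon_n$-solutions $u_n$, with $\varepsilon_n\le1/n$ and $\int u_n^{p^*}>\mu_0$, for which the conclusion fails with $C_0=n$.

\emph{Step 1: the most concentrated bubble.} The statement is invariant under the symmetries of the equation. So we may assume that $\ell(u_n)=1$ and $\int_{B_1}u_n^{p^*}=\mu_0$. Apply Lemma \ref{lem_local}(iii) on unit balls. A subsequence converges in $W^{1,p}_{\rm loc}(\R^N)$ to a nonzero solution of \eqref{eq_main}. The energies $E(u_n)$ need not be bounded, but the limit is a bubble by Theorem \ref{thm_Le}(i). After applying a fixed symmetry, and then those of Lemma \ref{lem_mod}, we may assume that \eqref{eq_setting} holds and that $\ell(u_n)$ has a finite positive limit.

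\emph{Step 2: cutting.} Define $R=R_n$ by $R^{-\alpha}=\sqrt n\,\varepsilon_n$. Then $R_n\to\infty$ and $\varepsilon_nR_n^\alpha\to0$. Apply Proposition \ref{prop_contact} and Lemma \ref{lem_dyadic} up to the radius $4R_n$. On $S=B_{2R}\setminus B_R$ we get
\begin{equation}\label{eq_neck}
\|\nabla u_n\|_{L^p(S)}+\|u_n\|_{L^{p^*}(S)}\le CR^{-\alpha/p},
\end{equation}
and also $\chi_Ru_n\to U$ in $D^{1,p}$. Let $\eta=\chi_R$ or $\eta=1-\chi_R$. Testing the equation for $u_n$ with $\eta\varphi$ shows that $\eta u_n$ satisfies the equation of Definition \ref{def_almost} with data
\[
F=\eta F_n+A(\nabla(\eta u_n))-\eta A(\nabla u_n),\qquad g=\eta g_n+\big(F_n-A(\nabla u_n)\big)\cdot\nabla\eta+(\eta-\eta^q)u_n^q .
\]
Outside $S$, the triple $(\eta u_n,F,g)$ equals $(u_n,F_n,g_n)$ or vanishes. On $S$ we use \eqref{eq_neck} together with $\|\nabla\eta\|_N\le C$, $\varepsilon_n\le R^{-\alpha}$ and $q>p-1$. This gives
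\[
\|F\|_{L^{p'}(S)}+\|g\|_{L^{p_*}(S)}\le CR^{-\alpha/p'},\qquad\|\nabla(\eta u_n)\|_{L^p(S)}\le CR^{-\alpha/p}.
\]
By H\"older's inequality, both $\chi_Ru_n$ and $u_n'=(1-\chi_R)u_n$ are $CR^{-\alpha}$-solutions. Their energies add up to $E(u_n)+O(R^{-\alpha})$.

\emph{Step 3: conclusion.} For large $n$, Proposition \ref{prop_one} applies to $z=\chi_Ru_n-U=u_n-U-u_n'$. It gives
\[
\|\nabla(u_n-U-u_n')\|_p^p+|E(u_n)-m-E(u_n')|\le CR^{-\alpha}=C\sqrt n\,\varepsilon_n .
\]
Moreover $u_n'=0$ on $B_R$, and $R\ge(n\varepsilon_n)^{-1/\alpha}$. For large $n$ the conclusion therefore holds with $C_0=n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
If $\delta(u)=0$, use Theorem \ref{thm_Le}(i). If $\delta(u)>1$, take $\nu=0$. Otherwise let $\varepsilon$ be as in \eqref{eq_deltaeps}, and put
\[
E=E(u),\qquad\bar\varepsilon=C_0^{1+2E/m}\varepsilon\le Ce^{CE}\delta(u).
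\]
Let $c_1\le\min\{\varepsilon_*,m/2\}$ be a small structural constant. If $\bar\varepsilon>c_1$, then $E\le E\bar\varepsilon/c_1$, and again $\nu=0$ works. So assume $\bar\varepsilon\le c_1$.

Starting from $u_0=u$, apply Proposition \ref{prop_remove} as long as $\int u_{k-1}^{p^*}>\mu_0$. The $k$-th step produces a bubble $U_k=U_{x_k,\lambda_k}$ and a $C_0^k\varepsilon$-solution $u_k\le u_{k-1}$. If $k-1\le2E/m$, then $C_0^k\varepsilon\le\bar\varepsilon$, so this step is allowed and lowers the energy by at least $m/2$. By induction, the process stops after $\nu\le2E/m$ steps. Then $E(u_\nu)\le2\bar\varepsilon$ by Lemma \ref{lem_local}(i). Summing geometric series, we obtain
\begin{equation}\label{eq_tails}
|E-\nu m|\le C\bar\varepsilon,\qquad\Big\|\nabla\Big(u_k-\sum_{j>k}U_j\Big)\Big\|_p^p\le C\bar\varepsilon\qquad(0\le k\le\nu).
\end{equation}

It remains to bound the interactions. Let $i<j$ and $t=\lambda_i\bar\varepsilon^{-1/\alpha}$. Since $u_i=0$ on $B_t(x_i)$, \eqref{eq_tails} gives $\|U_j\|_{L^{p^*}(B_t(x_i))}\le C\bar\varepsilon^{1/p}$. If $c_1$ is small, $B_t(x_i)$ therefore does not contain $B_{\lambda_j}(x_j)$. Hence $\lambda_j+|x_i-x_j|>t$, and so $U_j\ge cU_j(x_i)$ on $B_t(x_i)$. It follows that
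\[
\lambda_i^aU_j(x_i)\le C(\lambda_i/t)^a\bar\varepsilon^{1/p}=C\bar\varepsilon .
\]
Finally, $\lambda_i\le C_0\ell(u_{i-1})\le C_0\ell(u_{j-1})\le C_0^2\lambda_j$. Thus $Q(U_i,U_j)\le C\lambda_i^aU_j(x_i)\le C\bar\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_one}]
The distance from $u$ to the bubbles is bounded. So it suffices to prove the estimate, for large $n$, along any sequence $u_n$ as in the statement with $\delta_n=\delta(u_n)\to0$. By Theorem \ref{thm_main} and Lemma \ref{lem_mod}, we may assume that $z_n=u_n-U$ is admissible and tends to $0$ in $D^{1,p}$. By \eqref{eq_Elower} and Corollary \ref{cor_tests},
\[
\|\nabla z_n\|_p^{\max\{2,p\}}\le C\delta_n\|\nabla z_n\|_p+C\delta_n^2 .
\]
If $\|\nabla z_n\|_p\le\delta_n$, we are done. Otherwise divide by $\|\nabla z_n\|_p$.
\end{proof}

\section{Optimality and the proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

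Let $p$, $H$ and $\nu\ge2$ be as in Theorem \ref{thm_sharp}. We first check that fundamental solutions cannot always be added.

\begin{lemma}\label{lem_nosum}
There are distinct points $e_1,\dots,e_\nu$ and numbers $\lambda_1,\dots,\lambda_\nu>0$ such that $\Psi=\sum_i\lambda_i^{\alpha/p}\Phi(\cdot-e_i)$ is not $\Delta_p^H$-harmonic in $\R^N\setminus\{e_1,\dots,e_\nu\}$.
\end{lemma}

\begin{proof}
Suppose that all these sums are harmonic. Then $\operatorname{tr}(DA(\nabla\Psi)D^2\Psi)=0$ away from the poles, wherever $\nabla\Psi\ne0$. Letting $\nu-2$ of the weights tend to zero, we get the same identity for sums of two terms.

Let $x,\xi\ne0$. The field $A(\nabla\Phi(y))$ is a negative constant multiple of $y/r(y)^N$, so there is $y$ with $\nabla\Phi(y)=\xi$. Apply the identity at $x$ to $\Phi+k^{\alpha+1}\Phi(\cdot+ky)$, and let $k\to\infty$. This gives
\[
\operatorname{tr}\big(DA(\nabla\Phi(x)+\xi)D^2\Phi(x)\big)=0\qquad\text{if }\nabla\Phi(x)+\xi\ne0 .
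\]
Fix $\eta\ne0$. By continuity, $\operatorname{tr}(DA(\eta)D^2\Phi)=0$ in all of $\R^N\setminus\{0\}$.

After a linear change of variables, $\Phi$ is thus harmonic in the usual sense, positive, and homogeneous of degree $-\alpha$. Its restriction to the unit sphere is a positive eigenfunction of the spherical Laplacian. So it is constant, and $\alpha=N-2$. This means that $p=2$ and that $r^2$, and hence $H^2$, is a quadratic form. That case was excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
Fix $e_i$ and $\lambda_i$ as in Lemma \ref{lem_nosum}. Constants may now depend on them. By homogeneity we may assume that the sets $e_i+\cW_2$ are disjoint. For large $R$ put
\[
U_i=U_{Re_i,\lambda_i},\qquad r_i=r(\cdot-Re_i),\qquad d=\min_ir_i .
\]
We choose large constants $T$ and $L$ below, in this order, and then take $R$ much larger than $L$. Define
\[
f(x,v)=\begin{cases}U_i^q&\text{if }r_i<L,\\ v^q&\text{if }d\ge L,\end{cases}\qquad
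v_-=\max_iU_i,\qquad
v_+=\begin{cases}U_i+TR^{-\alpha}&\text{if }r_i<R,\\ Td^{-\alpha}&\text{if }d\ge R.\end{cases}
\]
The map $\mathcal Tv=\cG(f(\cdot,v))$ is order preserving. For large $R$ we have $f(\cdot,v_-)\ge U_i^q$ for every $i$, so $\mathcal Tv_-\ge v_-$.

\emph{Step 1: $\mathcal Tv_+\le v_+$.} Let $f_+=f(\cdot,v_+)$ and $v=\cG f_+$. On $\{d\ge L\}$ we have $f_+\le C_Td^{-N-p'}$. Thus $\int f_+\le C$, with $C$ independent of $T$, once $L$ is large in terms of $T$. Testing with $\min\{v,k\}$ and using the Sobolev inequality gives $|\{v>k\}|\le Ck^{-N/\alpha}$. Hence, for a fixed $\gamma<N/\alpha$ and every ball,
\[
\Big(t^{-N}\int_{B_{2t}(x)}v^\gamma\Big)^{1/\gamma}\le Ct^{-\alpha}.
\]
Apply \eqref{eq_sup} with $t$ a small multiple of $d(x)$. For $R$ large in terms of $T$ we obtain
\[
v\le C\big(1+C_TR^{-p'}\big)^{1/(p-1)}d^{-\alpha}\le C_1d^{-\alpha}\qquad\text{on }\{d\ge R\},
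\]
where $C_1$ is independent of $T$. Enlarge $C_1$ so that $U_i\le C_1r_i^{-\alpha}$ for all $i$, and set $T=2C_1$. Then $v_-\le v_+$.

On $\{r_i<R\}$ the function $f_+$ depends only on $r_i$. By comparison, $v\le\hat v(r_i)$ there, where $\hat v$ is the decreasing profile with
\[
\hat v(R)=C_1R^{-\alpha},\qquad t^{N-1}|\hat v'(t)|^{p-1}=\int_0^tf_+\,s^{N-1}ds .
\]
For $t\le L$ we have $\hat v'=U_i'$. For $L\le t\le R$,
\[
0\le t^{N-1}\big(|\hat v'|^{p-1}-|U_i'|^{p-1}\big)=\int_L^t\big[(U_i+TR^{-\alpha})^q-U_i^q\big]s^{N-1}ds\le C_TR^{-\alpha}\int_L^ts^{\alpha-p'-1}ds .
\]
The right-hand side is at most $C_TL^{-p'}$, while $t^{N-1}|U_i'|^{p-1}$ lies between two positive constants. Therefore
\[
\int_L^R\big(|\hat v'|-|U_i'|\big)dt\le C_TR^{-\alpha}\int_L^\infty t^{-\alpha-1}\int_L^ts^{\alpha-p'-1}ds\,dt\le C_TL^{-p'}R^{-\alpha}.
\]
Fix $L$ so large that this is at most $C_1R^{-\alpha}$. Then $\hat v\le U_i+TR^{-\alpha}$, and the claim follows.

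\emph{Step 2: the almost solution.} The iterates $\mathcal T^kv_-$ increase and stay below $v_+$. By dominated convergence and the continuity of $\cG$, they converge to a fixed point $u_R\in D^{1,p}$ with $v_-\le u_R\le v_+$. The residual $f(\cdot,u_R)-u_R^q$ is supported in $\{d\le L\}$, where it is bounded by $CR^{-\alpha}$. Hence
\begin{equation}\label{eq_deltaR}
\delta(u_R)\le CR^{-\alpha}.
\end{equation}
The two-sided bound gives $\|u_R-\sum_iU_i\|_{p^*}\to0$. Consequently $E(u_R)=\int u_R^{p^*}+o(1)\to\nu m$. In particular $u_R$ is not a bubble for large $R$, so $\delta(u_R)>0$.

\emph{Step 3: the distance to sums of bubbles.} By \eqref{eq_deltaR}, it remains to exclude the existence of a sequence $R\to\infty$ and of finite sums of bubbles $\sigma_R$ with
\begin{equation}\label{eq_close}
R^\alpha\|\nabla(u_R-\sigma_R)\|_p^p\to0 .
\end{equation}
Suppose they exist. If $\sigma_R$ has $k$ terms, then $km\le\int\sigma_R^{p^*}\to\nu m$, so $k\le\nu$ for large $R$. Pass to a subsequence along which $k$ is constant and each term, translated by any $-Re_i$, either has convergent parameters or tends weakly to zero in $L^{p^*}$.

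For a given term the first alternative occurs for at most one $i$. For a given $i$ it occurs for at least one term, because $\sigma_R(\cdot+Re_i)\rightharpoonup U_{0,\lambda_i}$. Hence $k=\nu$, and the terms have centers $Re_i+o(1)$ and scales $\lambda_i+o(1)$. It follows that $R^\alpha\sigma_R(R\,\cdot)\to\Psi$ locally uniformly away from the points $e_i$.

By \eqref{eq_close} and the Sobolev inequality, $W_R=R^\alpha u_R(R\,\cdot)$ converges to $\Psi$ in $L^{p^*}_{\rm loc}$ away from these points. On each compact subset of their complement, $-\Delta_p^HW_R=R^{-p'}W_R^q$ for large $R$. By Lemma \ref{lem_local}(iii), $\Psi$ is $\Delta_p^H$-harmonic there. This contradicts the choice of the $e_i$ and $\lambda_i$.
\end{proof}

\end{document}
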